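\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tot}{Tot}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\St}{\mathit{St}}
\newcommand{\qed}{\unskip\nobreak\hfill\hbox{ $\Box$}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theorembodyfont{\normalfont}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{Finitely generated cohomology algebras by way of Steinberg modules.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\sloppy

\begin{abstract}
Van der Kallen proved that $H^*(\SL_3,A)$ is a finitely generated algebra
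whenever $\SL_3$ acts on a finitely generated commutative algebra $A$ over a
field of characteristic two. We give a short proof, by writing down an acyclic
resolution of $A$ to which ordinary invariant theory applies. We need neither
universal cohomology classes nor the theorem of Friedlander and Suslin.
A small modification covers all reductive groups in positive characteristic.
\end{abstract}

\section{Introduction}
Let $G$ be an affine group scheme of finite type over a field $k$ of
characteristic $p>0$. By a \emph{$G$-algebra} we mean a commutative $k$-algebra
with a rational action of $G$ by algebra automorphisms. One says that $G$ has
property (CFG) if the rational cohomology $H^*(G,A)$ of every finitely
generated $G$-algebra $A$ is a finitely generated $k$-algebra.

Van der Kallen established (CFG) for $\SL_2$ in \cite{cohGrosshans} and for
$\SL_3$ in characteristic two in \cite{vdK}. Touz\'e and van der Kallen
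\cite{TvdK} later obtained it for all reductive groups. These proofs have a
common plan. The theorem of Friedlander and Suslin \cite{FS}, with its explicit
generators, controls the cohomology of a Frobenius kernel. A bound on good
filtration dimensions \cite{cohGrosshans,SvdK} and a first spectral sequence
lead from there to $H^*(G,\gr A)$, where $\gr A$ is the Grosshans graded
algebra. A second spectral sequence leads to $H^*(G,A)$. To make that one stop,
one constructs universal classes and matches them with the generators of
Friedlander and Suslin. The general construction of these classes \cite{Touze}
has been simplified in \cite{Touze2} (see also \cite{Lectures}), within the
same plan.

We give a direct proof of the theorem of \cite{vdK}. Of the ingredients just
listed it keeps only $\gr A$. There are two steps, both new as far as we know.
First, the tensor product of $A$ with a large Steinberg module $\St_r$ has a
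good filtration (section~\ref{large}). Second, for $p=2$ the algebra
$C=k[\mathfrak{sl}_3]\otimes\End(\St_1)$ has a differential that makes it a
resolution of $k$ (section~\ref{resolution}). Tensoring $A$ with $r$ Frobenius
twists of $C$ then gives an acyclic resolution of $A$. It is a finite module
over a finitely generated $G$-algebra, and so Haboush and Nagata finish the
proof.

Taking $n=3$ would not shorten anything, so we work with $\SL_n$. The proof is
complete at the end of section~\ref{resolution}. Section~\ref{odd} is a
supplement on odd characteristic and other groups.

\section{Standard facts}
Cohomology commutes with extension of the ground field, and finite generation
of an algebra descends along such an extension. So we take $k$ algebraically
closed. Let $G=\SL_n$, with diagonal torus $T$ and weight lattice $X$. Let $U$
be the upper unitriangular subgroup, whose roots are positive, and let $B=TU^-$
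be the lower triangular Borel group. As usual $\rho$ is the sum of the
fundamental weights, $G_r$ is the $r$-th Frobenius kernel, and $M^{(r)}$ is the
pull back of a module $M$ along the $r$-th power of the Frobenius endomorphism.
All modules have countable dimension.

For dominant $\lambda$ the module $\nabla(\lambda)=\ind_B^G\lambda\subset k[G]$
has highest weight $\lambda$, simple socle $L(\lambda)$, and only scalar
endomorphisms. The algebra
$$N=k[G/U^-]=\bigoplus_{\lambda}\nabla(\lambda)$$
is a domain, generated by finitely many minors.

\subsection{Invariants}\label{inv}
The theorems of Haboush \cite{Haboush} and Nagata \cite{Nagata} give the
following; see also \cite[\S2]{FvdK}.
\begin{enumerate}
\item[(a)] Let $R$ be a finitely generated $G$-algebra and $M$ a finitely
generated $R$-module with compatible $G$ action. Then $R^G$ is a finitely
generated algebra and $M^G$ is a finitely generated $R^G$-module. The same
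holds for $T$.
\item[(b)] Let $R\to R'$ be a surjection of $G$-algebras and $b\in R'^G$. Then
some $b^{p^s}$ lies in the image of $R^G$.
\end{enumerate}
Part (b) is often stated with an unspecified positive exponent. To get a power
of $p$, apply that version to $t+b\in R'[t]$, as in \cite{FvdK}. If $e$ is
prime to $p$, then $eb^{p^s}$ is a coefficient of $(t+b)^{ep^s}$.

\subsection{Good filtrations}\label{good}
Call a $G$-module \emph{good} if it has an exhaustive ascending filtration
whose layers are direct sums of modules $\nabla(\lambda)$.
\begin{enumerate}
\item[(a)] A module $M$ is good if and only if $H^1(G,M\otimes N)=0$. A good
module is acyclic, meaning that $H^i(G,M)=0$ for $i>0$. Its quotient by a good
submodule is good. See \cite{Friedlander}, \cite[II.4.13--4.17]{Jantzen}.
\item[(b)] A tensor product of good modules is good \cite[II.4.21]{Jantzen}.
\item[(c)] The module $k[G]$ is good under translation \cite[II.4.20]{Jantzen}.
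The coordinate ring $k[M_n]$ of the space of $n$ by $n$ matrices is good under
conjugation \cite[4.3]{AJ}.
\item[(d)] Put $\hgt\lambda=\sum_{\alpha>0}\langle\lambda,\alpha^\vee\rangle$
and let $M_{\leq i}$ be the largest submodule of $M$ whose weights have height
at most $i$. If $M$ is good, then $M_{\leq i}/M_{\leq i-1}$ is a direct sum of
modules $\nabla(\lambda)$ with $\hgt\lambda=i$. This is the usual reordering
of a good filtration \cite{Friedlander}, \cite[II.4.16]{Jantzen}.
\end{enumerate}

\subsection{Steinberg modules}\label{stein}
Let $q=p^r$. The module $\St_r=\nabla((q-1)\rho)=L((q-1)\rho)$ is self-dual.
As a $G_r$-module it is simple and projective. For dominant $\mu$ one has
$$\St_r\otimes\nabla(\mu)^{(r)}\cong\nabla((q-1)\rho+q\mu),$$
and likewise with $L$ for $\nabla$ \cite[II.3.17--3.19, II.10.2]{Jantzen}.
We write $\St$ for $\St_1$. It follows that
$\St_r\cong\St\otimes\St^{(1)}\otimes\cdots\otimes\St^{(r-1)}$, and that
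$\St\otimes M^{(1)}$ is good when $M$ is good.

For a subspace $W$ of $N$ put $W^{[q]}=\{f^q\mid f\in W\}$. Then
$\nabla(\mu)^{[q]}\cong\nabla(\mu)^{(r)}$. Multiplication
$\St_r\otimes\nabla(\mu)^{[q]}\to\nabla((q-1)\rho+q\mu)$ is nonzero, so up to a
scalar it is the isomorphism above. Thus in the ring $N$ we have
\begin{equation}\label{product}
\St_r\cdot\nabla(\mu)^{[q]}=\nabla((q-1)\rho+q\mu),\qquad
\St_r\cdot L(\mu)^{[q]}=L((q-1)\rho+q\mu).
\end{equation}

\section{Tensoring with a large Steinberg module}\label{large}
In this section $p$ is arbitrary.

\begin{Proposition}\label{steingood}
If $A$ is a finitely generated $G$-algebra, then $\St_r\otimes A$ is good for
all sufficiently large $r$.
\end{Proposition}

The idea is that $\gr A$ sits in a good algebra, its hull, and that the two
agree at all the highest weights that $\St_r$ can see.

\subsection{The hull}
The material of this subsection is due to Grosshans \cite{Grosshans} and
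Mathieu \cite{Mathieu}. Its relevance to (CFG) was noticed in
\cite{cohGrosshans}. For any $G$-algebra $A$ put
$$\gr A=\bigoplus_{i\geq0}A_{\leq i}/A_{\leq i-1},\qquad
\hull A=\ind_B^GA^U=\bigoplus_\lambda A^U_\lambda\otimes\nabla(\lambda).$$
Here $A_{\leq-1}=0$, the group $B$ acts on $A^U$ through $T$, and $A^U_\lambda$
is a weight space. The hull is a subalgebra of $A^U\otimes N$, with $G$ acting
on $N$ only. It is good.

The weight vectors of height $i$ in $A_{\leq i}$ are exactly those of height
$i$ in $A^U$. Projection onto them is a $B$-map $\pi_i:A_{\leq i}\to A^U$.
The corresponding $G$-map $A_{\leq i}\to\hull A$ sends $x$ to the function
$g\mapsto\pi_i(g^{-1}x)$, so its kernel is $A_{\leq i-1}$. These maps respect
products, and we use them to view $\gr A$ as a subalgebra of $\hull A$.
An element $a$ of $A^U_\lambda$ goes to $a\otimes v$, with $v$ a highest weight
vector of $\nabla(\lambda)$. Hence
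\begin{equation}\label{socle}
A^U_\lambda\otimes L(\lambda)\subseteq\gr A.
\end{equation}
If $A$ is good, then $\gr A=\hull A$ by \ref{good}(d).

\begin{Lemma}[Grosshans, Mathieu]\label{power}
Let $A$ be finitely generated. Then so is $A^U$, and there is $q=p^s$ with
$h^q\in\gr A$ for all $h\in\hull A$.
\end{Lemma}
\paragraph{Proof}
The algebras $A^U\cong A^{U^-}\cong(A\otimes N)^G$ and
$\hull A=(A^U\otimes N)^T$ are finitely generated by \ref{inv}(a). So it is
enough to find a $q$ for one $h$ at a time.

Let $G$ act on $A'=A\otimes k[G]$ by right translation on the second factor.
Then $A'$ is good, so $\bigoplus_iA'_{\leq i}\to\hull A'$ is a surjection of
algebras. A second copy $G'$ of $G$ acts on $A'$, by the given action on $A$
and left translation on $k[G]$. The two actions commute, and $(A')^{G'}\cong A$
as a $G$-algebra. On $G'$-invariants our surjection therefore restricts to
$\bigoplus_iA_{\leq i}\to\hull A$, whose image is $\gr A$.
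Apply \ref{inv}(b) to $G'$.\qed

\subsection{Weights congruent to $-\rho$}
\begin{Lemma}\label{full}
Let $A$ be finitely generated. If $r$ is sufficiently large, then $\gr A$
contains $A^U_\lambda\otimes\nabla(\lambda)$ for every dominant $\lambda$ with
$\lambda+\rho\in p^rX$.
\end{Lemma}
\paragraph{Proof}
Take $q=p^s$ from lemma \ref{power} and let $r\geq s$. Choose finitely many
weight vectors that generate $A^U$. A monomial of weight $\lambda$ in these
generators can be written as $bc^q$, where $b$ and $c$ are monomials and all
exponents in $b$ are less than $q$. The weights $\beta$ of $b$ and $\gamma$ of
$c$ are dominant, $\lambda=\beta+q\gamma$, and $\beta$ lies in a finite set
that does not depend on $r$.

Suppose $\lambda+\rho\in p^rX$. Then $\beta+\rho$ is strictly dominant and
divisible by $q$, so $\beta=(q-1)\rho+q\mu$ with $\mu$ dominant. There are
finitely many possibilities for $\mu$. For each simple root $\alpha$ we have
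$$q\langle\gamma,\alpha^\vee\rangle\geq
p^r-\langle\beta+\rho,\alpha^\vee\rangle.$$
So once $r$ exceeds a bound independent of the monomial, all weights of the
$B$-module $L(\mu)\otimes\gamma$ are dominant. By Kempf vanishing
\cite[II.4.5]{Jantzen} the functor $R^1\ind_B^G$ then kills the kernel of the
projection $L(\mu)\otimes\gamma\to\mu+\gamma$. Inducing this projection gives
the multiplication $L(\mu)\otimes\nabla(\gamma)\to\nabla(\mu+\gamma)$, which
is thus surjective. Now (\ref{product}) yields
$$L(\beta)\cdot\nabla(\gamma)^{[q]}
=\St_s\cdot\bigl(L(\mu)\cdot\nabla(\gamma)\bigr)^{[q]}
=\St_s\cdot\nabla(\mu+\gamma)^{[q]}=\nabla(\lambda).$$
The algebra $\gr A$ contains $b\otimes L(\beta)$ by (\ref{socle}), and
$c^q\otimes\nabla(\gamma)^{[q]}$ by the choice of $q$. So it contains their
product $bc^q\otimes\nabla(\lambda)$.\qed

\paragraph{Proof of Proposition \ref{steingood}}
Suppose $F=\Hom_{G_r}(\St_r,\nabla(\lambda))$ is nonzero. As $\St_r$ is simple
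for $G_r$, the $G$-module $\St_r\otimes F$ embeds in $\nabla(\lambda)$. It then
contains $L(\lambda)$ and has highest weight $\lambda$. So
$\lambda-(p^r-1)\rho$ is a weight of $F$. Since $G_r$ acts trivially on $F$,
this forces $\lambda+\rho\in p^rX$.

Take $r$ as in lemma \ref{full}. Then $Q=\hull A/\gr A$ is a quotient of a
direct sum of modules $\nabla(\lambda)$ with $\lambda+\rho\notin p^rX$. As
$\St_r$ is projective for $G_r$, we get $\Hom_{G_r}(\St_r,Q)=0$. So the first
term vanishes in the exact sequence
$$(\St_r\otimes Q)^G\to H^1(G,\St_r\otimes\gr A)\to
H^1(G,\St_r\otimes\hull A).$$
The last term vanishes because the hull is good, so the middle one vanishes
too. By induction $H^1(G,\St_r\otimes A_{\leq i})=0$ for all $i$, and in the
limit $H^1(G,\St_r\otimes A)=0$.

This holds, for large $r$, for any finitely generated $G$-algebra. Apply it to
$A\otimes N$ and use \ref{good}(a).\qed

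\section{A resolution in characteristic two}\label{resolution}
Let $p=2$, so that differential graded algebras involve no signs. Put
$E=\End(\St)\cong\St\otimes\St$, in degree zero. Let $S=k[\mathfrak{sl}_n]$,
graded by polynomial degree. It is the cokernel of multiplication by the trace
on $k[M_n]$, so it is good.

\begin{Lemma}\label{res}
The graded algebra $C=S\otimes E$ has a $G$-equivariant derivation $d$ of
degree one for which $0\to k\to C^0\to C^1\to\cdots$ is an exact complex.
\end{Lemma}
\paragraph{Proof}
As $G$ is smooth, $k[G_1]\cong k[z_1,\dots,z_m]/(z_1^2,\dots,z_m^2)$ with
$m=\dim G$. Its module of K\"ahler differentials is free on the $y_i=dz_i$.
Let $D$ be the \emph{symmetric} algebra of this module over $k[G_1]$. Thus
$$D=\bigotimes_{i=1}^m k[z_i,y_i]/(z_i^2),\qquad \deg z_i=0,\quad\deg y_i=1.$$
The derivation $d=\sum_iy_i\,\partial/\partial z_i$ has square zero. In the
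$i$-th factor it sends $z_iy_i^j$ to $y_i^{j+1}$ and kills $y_i^j$. So each
factor is a resolution of $k$, and hence $D$ is one. Further, $d$ is the only
derivation that sends each $f\in k[G_1]$ to $df$ and each $df$ to zero. It is
therefore equivariant for the action of $G_1\rtimes G$ that comes from the
action $(h,g)\cdot x=hgxg^{-1}$ on the scheme $G_1$.

Let $G_1\rtimes G$ act on $E$ through the homomorphism $(h,g)\mapsto hg$ to
$G$. Consider the functor
$$\Phi(M)=(M\otimes E)^{G_1\rtimes1}=\Hom_{G_1}(\St,M\otimes\St)$$
from $G_1\rtimes G$-modules to $G$-modules. It is exact because $\St$ is
projective for $G_1$, and $\Phi(k)=k$ because $\St$ is simple for $G_1$. So the
differential graded algebra $\Phi(D)$ is a resolution of $k$.

The left invariant forms give $D=S\otimes k[G_1]$, where $G_1\rtimes1$ acts
trivially on $S$ and $G$ acts on $S$ by conjugation. Evaluation at the identity
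is a $G$-equivariant isomorphism of algebras $\Phi(k[G_1])\to E$. Hence
$\Phi(D)=S\otimes E$.\qed

\begin{Remark}
The pieces of this construction are known. For a $G_1$-module $M$ the complex
$(D\otimes M)^{G_1}$ is the Koszul complex of May and Priddy \cite{May,Priddy}
for restricted Lie algebra cohomology. The differential
$y\,\partial/\partial z$ is familiar from functor cohomology \cite{FLS},
\cite[5.10]{Lectures}. The module $\End(\St_r)$ is used to prove geometric
reductivity in \cite{Haboush,CPSvdK}, and $\Phi$ is a variant of Frobenius
contraction in the form given to it by Donkin \cite{GK}.
\end{Remark}

\begin{Theorem}\label{main}
In characteristic two $\SL_n$ has property (CFG). In particular $\SL_3$ does.
\end{Theorem}
\paragraph{Proof}
Let $A$ be a finitely generated $G$-algebra. By proposition \ref{steingood}
we may choose $r$ so that $\St_r\otimes A$ is good. Put
$$K=A\otimes C\otimes C^{(1)}\otimes\cdots\otimes C^{(r-1)},\qquad
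R=A\otimes S\otimes S^{(1)}\otimes\cdots\otimes S^{(r-1)}.$$
By lemma \ref{res} and the K\"unneth formula, the differential graded algebra
$K$ is a resolution of $A$.

Define $P_0=k$ and $P_{i+1}=S\otimes\St\otimes P_i^{(1)}$. These modules are
good by \ref{good}(b) and \ref{stein}. As a $G$-module $K$ is
$(\St_r\otimes A)\otimes P_r$. So it is good, and all its terms are acyclic.
Writing $C^*(G,-)$ for the Hochschild complex with its cup product, we thus
have quasi-isomorphisms of differential graded algebras
\begin{equation}\label{qis}
C^*(G,A)\longrightarrow\Tot C^*(G,K)\longleftarrow K^G.
\end{equation}
Hence $H^*(G,A)\cong H^*(K^G)$ as algebras.

Now $R$ is a finitely generated $G$-algebra, and it is central in
$K=R\otimes\End(\St_r)$. By \ref{inv}(a) the algebra $R^G$ has finitely many
homogeneous generators $x_1,\dots,x_l$, and $K^G$ is a finite $R^G$-module. So
$K^G$ is a finite module over the noetherian ring $Z=k[x_1^2,\dots,x_l^2]$. As
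$d(x_i^2)=2x_i\,dx_i=0$, the differential is $Z$-linear. Therefore $H^*(K^G)$
is a finite module over the image of $Z$, and so it is a finitely generated
algebra.\qed

\section{Other characteristics and other groups}\label{odd}
Let $p$ be odd. Section \ref{large} still applies. In section \ref{resolution}
we replace complexes by the $p$-complexes of Troesch \cite{Troesch}, which were
first applied to (CFG) by Touz\'e \cite{Touze}.

A \emph{$p$-complex} is a nonnegatively graded vector space with an operator
$d$ of degree one such that $d^p=0$. On a tensor product one takes
$d\otimes1+1\otimes d$, without signs. We call a $p$-complex \emph{free} if it
is free over $k[d]/(d^p)$. This amounts to $\ker d=\im d^{p-1}$ and
$\ker d^{p-1}=\im d$, so it is preserved by exact functors. Over $k[d]/(d^p)$
free, projective and injective modules coincide, and the tensor product of a
free module with any module is free.

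\begin{Lemma}[Troesch]\label{troesch}
Give $P=k[u_0,\dots,u_{p-1}]$ the grading with $\deg u_j=j$ and the derivation
with $du_j=u_{j+1}$, where $u_p=0$. Then $P/(u_0^pP+k)$ is free.
\end{Lemma}
\paragraph{Proof}
The span $W$ of the variables is free. For $0<j<p$ so is $\Lambda^jW$, being a
summand of $W^{\otimes j}$. For $e>0$ the exact Koszul complex
$$0\to S^{e-p}W\to\Lambda^{p-1}W\otimes S^{e-p+1}W\to\cdots\to
W\otimes S^{e-1}W\to S^eW\to0$$
thus has an even number of inner terms, all free. (Negative symmetric powers
are zero.) Syzygies over $k[d]/(d^p)$ have period two, so $S^eW$ and $S^{e-p}W$
agree up to free summands. Hence $S^eW$ is free if $p\nmid e$, and is the sum
of $k$ and a free module if $p\mid e$. In the latter case $u_0^e$ spans such a
summand $k$, as it lies in $\ker d$ but not in $\im d$. So $P/k[u_0^p]$ is
free. Multiplication by $u_0^p$ is an injective endomorphism of this module,
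so its cokernel $P/(u_0^pP+k)$ is free.\qed

\begin{Theorem}\label{oddthm}
In odd characteristic $\SL_n$ has property (CFG).
\end{Theorem}
\paragraph{Proof}
Let $J$ be the group scheme whose points over a $k$-algebra $\mathcal O$ are
$G_1(\mathcal O[t]/(t^p))$, and put $D=k[J]$. For $f\in k[G_1]$ define
$f_j\in D$, of degree $j$, by $f(x)=\sum_{j<p}f_j(x)t^j/j!$, and put $f_p=0$.
As $k[G_1]\cong k[z_1,\dots,z_m]/(z_1^p,\dots,z_m^p)$, the $(z_i)_j$ identify
$D$ with a tensor product of $m$ copies of $P/(u_0^p)$. This gives $D$ a
derivation $d$, and $D/k$ is free by lemma \ref{troesch}. By the Leibniz rule
$d(f_j)=f_{j+1}$ for every $f$. So $d$ is equivariant for the action
$(h,g)\cdot x=hgxg^{-1}$ of $G_1\rtimes G$ on $J$.

Multiplication identifies the scheme $J$ with $G_1\times J'$, where $J'$
consists of the matrices $1+Y_1t+\cdots+Y_{p-1}t^{p-1}$ of determinant one.
We now put $S=k[J']$. The coefficient of $t^j$ in the determinant is $\tr Y_j$
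plus a polynomial in the entries of $Y_1,\dots,Y_{j-1}$. So $S$ is the quotient
of $k[M_n]^{\otimes(p-1)}$ by a regular sequence of invariants, and it is good.
With $E$ and $\Phi$ as in section \ref{resolution} we get a $p$-complex
$C=\Phi(D)=S\otimes E$ whose operator is a derivation and for which $C/k$ is
free.

Given $A$, define $r$, $K$, $R$ and the $x_i$ as in the proof of theorem
\ref{main}. Again $K$ is good, and $K^G$ is finite over the central subalgebra
$Z=k[x_1^p,\dots,x_l^p]$, which is killed by $d$. Since $K/A$ is free,
$$\bar K:\qquad K^0\xrightarrow{d}K^1\xrightarrow{d^{p-1}}K^p
\xrightarrow{d}K^{p+1}\xrightarrow{d^{p-1}}K^{2p}\longrightarrow\cdots$$
is an acyclic resolution of $A$. An element $z\in Z$ of degree $pe$ acts on
$\bar K$ by an equivariant $A$-linear chain map of degree $2e$. As $\bar K^G$
is a $Z$-submodule of $K^G$, the $Z$-module $H^*(G,A)\cong H^*(\bar K^G)$ is
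finite.

Consider (\ref{qis}) with $\bar K$ for $K$. The first map is one of left
$C^*(G,A)$-modules, the second is $Z$-linear, and on the middle term the two
actions commute. So $z$ acts on $H^*(G,A)$ as right multiplication by the class
$z\cdot1$. The classes $x_i^p\cdot1$, together with finitely many $Z$-module
generators, therefore generate the algebra $H^*(G,A)$.\qed

\paragraph{}
The usual transfer to subgroups \cite{cohGrosshans,TvdK} now recovers the
theorems of Touz\'e and van der Kallen and of Friedlander and Suslin.

\begin{Corollary}
Over a field of positive characteristic, reductive groups and finite group
schemes have property (CFG).
\end{Corollary}
\paragraph{Proof}
Embed such a group scheme $H$ in some $G=\SL_n$. Then $G/H$ is affine
\cite{Richardson}, \cite[I.5.5]{Jantzen}, so that
$H^*(H,A)\cong H^*(G,(k[G]\otimes A)^H)$ by \cite[I.4.6, I.5.13]{Jantzen}.
If $A$ is finitely generated, then so is $(k[G]\otimes A)^H$, by invariant
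theory for $H$.\qed

\begin{thebibliography}{99}
\bibitem{AJ} H. H. Andersen, J. C. Jantzen, Cohomology of induced
representations for algebraic groups, Math. Ann. 269 (1984), 487--525.
\bibitem{CPSvdK} E. Cline, B. Parshall, L. Scott, W. van der Kallen, Rational
and generic cohomology, Invent. Math. 39 (1977), 143--163.
\bibitem{FLS} V. Franjou, J. Lannes, L. Schwartz, Autour de la cohomologie de
Mac Lane des corps finis, Invent. Math. 115 (1994), 513--538.
\bibitem{FvdK} V. Franjou, W. van der Kallen, Power reductivity over an
arbitrary base, Documenta Math., Extra Volume Suslin (2010), 171--195.
\bibitem{Friedlander} E. M. Friedlander, A canonical filtration for certain
rational modules, Math. Z. 188 (1985), 433--438.
\bibitem{FS} E. M. Friedlander, A. Suslin, Cohomology of finite group schemes
over a field, Invent. Math. 127 (1997), 209--270.
\bibitem{GK} M. Gros, M. Kaneda, Contraction par Frobenius et modules de
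Steinberg, arXiv:1707.00960.
\bibitem{Grosshans} F. D. Grosshans, Contractions of the actions of reductive
algebraic groups in arbitrary characteristic, Invent. Math. 107 (1992),
127--133.
\bibitem{Haboush} W. J. Haboush, Reductive groups are geometrically reductive,
Ann. of Math. 102 (1975), 67--83.
\bibitem{Jantzen} J. C. Jantzen, Representations of algebraic groups, second
edition, Amer. Math. Soc., 2003.
\bibitem{Mathieu} O. Mathieu, Filtrations of $G$-modules, Ann. Sci. \'Ecole
Norm. Sup. 23 (1990), 625--644.
\bibitem{May} J. P. May, The cohomology of restricted Lie algebras and of Hopf
algebras, Bull. Amer. Math. Soc. 71 (1965), 372--377.
\bibitem{Nagata} M. Nagata, Invariants of a group in an affine ring, J. Math.
Kyoto Univ. 3 (1964), 369--377.
\bibitem{Priddy} S. B. Priddy, Koszul resolutions, Trans. Amer. Math. Soc. 152
(1970), 39--60.
\bibitem{Richardson} R. W. Richardson, Affine coset spaces of reductive
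algebraic groups, Bull. London Math. Soc. 9 (1977), 38--41.
\bibitem{SvdK} V. Srinivas, W. van der Kallen, Finite Schur filtration
dimension for modules over an algebra with Schur filtration, arXiv:0706.0604.
\bibitem{Touze} A. Touz\'e, Universal classes for algebraic groups, Duke Math.
J. 151 (2010), 219--249.
\bibitem{Touze2} A. Touz\'e, A construction of the universal classes for
algebraic groups with the twisting spectral sequence, arXiv:1106.6183.
\bibitem{TvdK} A. Touz\'e, W. van der Kallen, Bifunctor cohomology and
cohomological finite generation for reductive groups, Duke Math. J. 151
(2010), 251--278.
\bibitem{Troesch} A. Troesch, Une r\'esolution injective des puissances
sym\'etriques tordues, Ann. Inst. Fourier 55 (2005), 1587--1634.
\bibitem{cohGrosshans} W. van der Kallen, Cohomology with Grosshans graded
coefficients, arXiv:math/0108066.
\bibitem{vdK} W. van der Kallen, A reductive group with finitely generated
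cohomology algebras, arXiv:math/0403361.
\bibitem{Lectures} W. van der Kallen, Lectures on bifunctors and finite
generation of rational cohomology algebras, arXiv:1208.3097.
\end{thebibliography}

\end{document}
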